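\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Main result}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem*{definition*}{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\sx}{\mathsf x}
\newcommand{\sE}{\mathsf E}
\newcommand{\sR}{\mathsf R}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Tr}{\operatorname{Tr}}
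\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.} }

\title{Haag Duality up to Finite Index for All Gapped 2D Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The operator-algebraic theory of anyons rests on Haag duality for cones. This property has been proved for large families of exactly solvable models, but it is known to fail for some gapped ground states. We show that a spectral gap bounds the failure. For every gapped ground state of a finite-range spin system on $\ZZ^2$ and every cone, the inclusion of the cone algebra in the commutant of the complementary algebra has finite Jones index. The bound depends only on the local dimension, the range and strength of the interaction, and the gap. No translation invariance, frustration-freeness, local gap or area law is assumed. As a consequence, approximate Haag duality holds almost surely in every stationary random family of gapped ground states.
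\end{abstract}

\maketitle

\section{Introduction}

Haag duality states that every operator commuting with the observables outside a region belongs to the algebra of that region. It entered mathematical physics through the theory of superselection sectors \cite{DHR}. For quantum spin chains it follows from a spectral gap \cite{Ma}. In two dimensions the relevant regions are cones, and the first proofs concerned the toric code and the abelian quantum double models \cite{Na12,FN}. Ogata \cite{Og} introduced an approximate form of the duality that is stable within a phase, and showed that for a gapped ground state it yields a braided $C^*$-tensor category of anyons.

Ogata, P\'erez-Garc\'ia and Ruiz-de-Alarc\'on \cite{OPR} proved approximate Haag duality for the tensor network fixed points built from biconnected $C^*$-weak Hopf algebras, and exact duality after a coarse-graining. Haag duality has since been derived from local topological order with an additional axiom \cite{NPW}, from the entanglement bootstrap axioms \cite{KO}, and from a strict form of the area law \cite{LvL}. Each of these results assumes structure beyond the gap.

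Some assumption is needed. Wallick and Wilming \cite{WW} showed that gapped ground states containing a non-abelian anyon violate even approximate Haag duality. Exact duality also fails for some cones in the translation-invariant cluster state \cite{Almost}. This leaves the question of how badly the duality can fail in a gapped system. The natural measure is the Jones index, which was used for pairs of cones in \cite{Na13}. Our main results are the following.

\begin{mainresult}[Theorem~\ref{thm:main}]
Let $\omega$ be any gapped ground state of a finite-range interaction on $\ZZ^2$. For every cone $\Lambda$,
\[
\big[\pi(\cA_{\Lambda^c})':\pi(\cA_\Lambda)''\big]\le C,
\]
where $C$ depends only on the local dimension, the range and strength of the interaction, and the gap. The same holds for every region with $n$ unbounded edges, with a constant that also depends on $n$.
\end{mainresult}

\begin{mainresult}[Theorem~\ref{thm:stat}]
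In every stationary random family of gapped ground states, approximate Haag duality holds almost surely. Moreover, almost surely, for every apex and every axis, Haag duality holds for all but countably many opening angles.
\end{mainresult}

By the two counterexamples above, $C$ cannot be replaced by $1$ in the first result, and neither stationarity nor the exceptional angles can be dropped from the second. The second result covers disordered systems and almost every member of a quasi-periodic family, whether or not the phase is chiral. It contains the first main result of \cite{OPR}: the states considered there are translation invariant and are the unique frustration-free states of commuting projector interactions, so they are gapped. Exact duality for \emph{all} cones of the coarse-grained lattice, the second result of \cite{OPR}, is a special feature of those models and is not recovered here.

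The proof bounds the index by a conditional mutual information. That this quantity vanishes exactly when Haag duality holds is a theorem of Liu and van Luijk \cite{LvL}, and we follow them in using recovery maps. To bound it we draw on OpenAI's proof of the two-dimensional area law \cite{OAI}. That theorem concerns unique ground states of finite systems and does not apply to a gapped state of the infinite system, so we prove what we need in full. The following ideas come from \cite{OAI}: optimized nested filters and the subvolume bound of Section~\ref{sec:sub}, the positive constraints $|v_x|$, the comparison with an auxiliary entangled pair, the use of moving cuts with small conditional mutual information, and the amplification of a sublinear information bound. Related filter estimates are used in \cite{Sto}. In place of the replica construction of \cite{OAI}, we work with one copy of the system and cancel the energy cost of the filters by a local counterterm. The other main new step is a bound, uniform in the size, on the mutual information of regions that touch at finitely many points.

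We now give the setting. Let $\cA$ be the quasi-local algebra of $\ZZ^2$ with one-site algebra $\mathrm M_d$. For $\Lambda\subset\RR^2$, let $\cA_\Lambda$ be the subalgebra of $\Lambda\cap\ZZ^2$. Distances are taken in the sup norm, and $X^{+a}$ is the set of sites within distance $a$ of $X$. A set $P$ \emph{splits} $Z$ if $Z$ meets both $P$ and $P^c$. An interaction is a family of self-adjoint operators $h_x$, $x\in\ZZ^2$, with $h_x$ supported in $\{x\}^{+R_0}$ and $\|h_x\|\le J$. It generates a dynamics $\tau_t$.

\begin{definition*}
A state $\omega$ is a \emph{gapped ground state}, with gap $\gamma>0$, if for all local $a$
\[
\sum_x\omega(a^*[h_x,a])\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big).
\]
\end{definition*}

Equivalently, $\omega$ is invariant and the Hamiltonian of its GNS triple $(\sH,\pi,\Omega)$ satisfies $H\Omega=0$ and $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. Such a state is pure \cite[Section~5.3.3]{BR}. We omit $\pi$ and write $\cR(\Lambda)=\pi(\cA_\Lambda)''$, which is a factor. Constants $C,c>0$ depend only on $(d,R_0,J,\gamma)$ unless we say otherwise.

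A cone is an open sector of $\RR^2$ with any apex and half-angle $\varphi\in(0,\pi)$. The cone $\Lambda_\varepsilon$ has the same apex and axis as $\Lambda$, and half-angle $\varphi+\varepsilon$. \emph{Haag duality} for $\Lambda$ means $\cR(\Lambda^c)'=\cR(\Lambda)$. We prove approximate Haag duality in the form
\begin{equation}\label{eq:AHD}
\cR(\Lambda^c)'\subset\cR(\Lambda_\varepsilon)\qquad\text{for all cones $\Lambda$ and all small $\varepsilon>0$}.
\end{equation}
This is the definition in \cite{Og,OPR} with all unitaries equal to $1$.

\begin{definition*}
For factors $\cM\subset\cN$, the \emph{index} $[\cN:\cM]$ is the infimum of all $\mu$ for which some normal conditional expectation $\cE:\cN\to\cM$ satisfies $\mu\,\cE(b)\ge b$ for all $b\ge0$.
\end{definition*}

For infinite-dimensional factors this is the Jones--Kosaki index \cite{PP,Ko}.

\begin{definition*}
An \emph{edge} is an unbounded curve $[0,\infty)\to\RR^2$ that stays in one closed coordinate quadrant and along which $|y_1|$ and $|y_2|$ are non-decreasing. A region $\Lambda\subset\RR^2$ \emph{has $n$ edges} if its boundary is contained in the union of a bounded set and $n$ edges.
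\end{definition*}

Every ray is eventually an edge. Thus cones have two edges, as do the cone-like regions of \cite{OPR}, and a union of $k$ cones has $2k$ edges.

Section~\ref{sec:suff} gives a sufficient condition for finite index in terms of entropies of finite regions. Section~\ref{sec:ent} derives from the gap a sublinear bound on the mutual information across a thin collar. Section~\ref{sec:proof} verifies the sufficient condition and proves both main results. Appendix~\ref{app} contains some finite-dimensional estimates.

\section{A sufficient condition for finite index}\label{sec:suff}

\subsection{Entropies in the infinite system}

In this section $\omega$ is any pure state. For finite $D$ we have $\sH=\sH_D\otimes\sK$, and $\Omega\in\sH_D\otimes\sK_0$ for a minimal finite-dimensional subspace $\sK_0\subset\sK$. Hence a partition of $\ZZ^2$ into one cofinite set and finitely many finite sets defines a pure state of a finite-dimensional system. Entropies $S$ and mutual informations $I$ refer to this state unless another is indicated, and juxtaposition denotes disjoint union.

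We use strong subadditivity freely. Purity gives $S(A)=S(A^c)$, hence $S(X|P)=-S(X|Q)$ for a partition $X,P,Q$, and $I(X:Y|P)=I(X:Y|Q)$ for a partition $X,Y,P,Q$. We also use the continuity bound \cite{Wi}
\begin{equation}\label{eq:cont}
\|\rho-\sigma\|_1\le\epsilon\quad\Longrightarrow\quad|S(X|P)_\rho-S(X|P)_\sigma|\le\epsilon\log\dim\sH_X+C\sqrt\epsilon .
\end{equation}

For finite $X$ and any $P$ disjoint from it, let $S(X|P)$ be the infimum of $S(X|P\cap D)$ over finite $D$. For $\Lambda'\subset\Lambda''$ with finite difference $X$, put
\[
\Delta(\Lambda',\Lambda'')=S(X|\Lambda')+S\big(X|(\Lambda'')^c\big),\qquad \Delta_X(\Lambda)=\Delta(\Lambda\setminus X,\Lambda\cup X).
\]
Purity gives
\begin{equation}\label{eq:Delta}
\Delta_X(\Lambda)=\inf_{D\supset X\text{ finite}}I\big(X:D^c\,\big|\,(\Lambda\cap D)\setminus X\big)\ge0 .
\end{equation}
By the chain rule, $\Delta(\Lambda',\Lambda''')=\Delta(\Lambda',\Lambda'')+\Delta(\Lambda'',\Lambda''')$ whenever $\Lambda'\subset\Lambda''\subset\Lambda'''$.

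\subsection{Reduction of the index to finite systems}

We use the theorem of Fawzi and Renner \cite{FR}: for every state $\rho_{XPO}$ there is a channel from $P$ to $PO$ that maps $\rho_{XP}$ to a state $\sigma$ with $\|\sqrt\rho\sqrt\sigma\|_1\ge e^{-I(X:O|P)/2}$. The case $\beta=0$ of the next result is due to \cite{LvL}.

\begin{theorem}\label{thm:suff}
If $\Delta_X(\Lambda)\le\beta$ for all finite $X$, then $[\cR(\Lambda^c)':\cR(\Lambda)]\le e^\beta$. If $\beta=0$, Haag duality holds for $\Lambda$.
\end{theorem}

\begin{proof}
Put $\cM=\cR(\Lambda)$ and $\cN=\cR(\Lambda^c)'$, and extend $\omega$ to $\mathcal B(\sH)$ as the vector state of $\Omega$.

\step1 Let $X_i\uparrow\ZZ^2$ be finite. Choose finite $D_i\supset X_i$ with $I(X_i:D_i^c|P_i)\le\beta+1/i$, where $P_i=(\Lambda\cap D_i)\setminus X_i$. Put $Q_i=D_i\setminus(\Lambda\cup X_i)$. The dual of the Fawzi--Renner channel, composed with the compression to $\sK_0$ and tensored with the identity on $X_i$, is a unital completely positive map
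\[
\cE_i:(\cA_{Q_i})'\to\cA_{X_i\cup P_i}.
\]
It is an $\cA_{X_i}$-bimodule map. If $b\in\cN$, then $\cE_i(b)$ commutes with $\cA_{X_i\setminus\Lambda}$, and so it lies in $\cM$.

The $C^*$-algebras $\cA_{X_k\setminus\Lambda}\,\cN$ increase with $k$, and each lies in the domain of $\cE_i$ for $i\ge k$. Let $\mathfrak B\supset\cA\cup\cN$ be the norm closure of their union. A pointwise weak limit of the $\cE_i$ along an ultrafilter gives a unital positive $\cA$-bimodule map $\cE:\mathfrak B\to\mathcal B(\sH)$ with $\cE(\cN)\subset\cM$. Put $\phi=\omega\circ\cE$. Since fidelity does not decrease under the measurement $\{b,1-b\}$,
\begin{equation}\label{eq:fid}
e^{-\beta/2}\le\sqrt{\phi(b)\omega(b)}+\sqrt{(1-\phi(b))(1-\omega(b))}\qquad(b\in\mathfrak B,\ 0\le b\le1).
\end{equation}

\step2 Let $z\in\mathfrak B^{**}$ be the central projection supporting the representation on $\sH$, and put $\phi_n=\phi(z\,\cdot)$. On $\cA$ we have $\phi_n\le\phi=\omega$, so purity gives $\phi_n=p\,\omega$ on $\cA$ for a number $p$. As $\phi_n$ is normal and $\cA$ is irreducible, $\phi_n=p\,\omega$ on all of $\mathfrak B$. By Kaplansky's theorem we may let $b\to z$ in \eqref{eq:fid}, which gives $p\ge e^{-\beta}$. Thus $\phi(a^*ba)\ge e^{-\beta}\omega(a^*ba)$ for $a\in\cA$ and $b\ge0$. Since $\Omega$ is cyclic for $\cA$,
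\[
\cE(b)\ge e^{-\beta}b\qquad(b\ge0).
\]
If $\beta=0$, applying this to $b$ and to $\|b\|-b$ gives $\cE(b)=b$, so $\cN=\cM$.

\step3 Let $\cE_n:\cN\to\cM$ be the normal part of $\cE|_{\cN}$. The identity map is normal, so $\cE_n(b)\ge e^{-\beta}b$ for $b\ge0$. The map $\cE_n$ is an $\cA_\Lambda$-bimodule map, hence an $\cM$-bimodule map by normality. So $\cE_n(1)$ is central in the factor $\cM$, and is a scalar in $[e^{-\beta},1]$. Dividing by it gives the required conditional expectation.
\end{proof}

\section{Entanglement properties of gapped ground states}\label{sec:ent}

From now on $\omega$ is a gapped ground state. The aim of this section is the following.

\subsection{Statement and nested filters}

\begin{theorem}\label{thm:collar}
There is $\kappa\in(0,1/4)$, depending only on $(d,R_0,J,\gamma)$, such that every rectangle $X$ with sides at most $r$ satisfies
\[
S(X)\le Cr^{1+\kappa/2},\qquad I\big(X:(X^{+w})^c\big)\le Cr^{1-\kappa/2},\qquad\text{where } w=\lceil r^{1-\kappa}\rceil .
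\]
\end{theorem}

Let $P_1\subset\dots\subset P_K$ be finite subsystems, called \emph{cuts}, which may contain an ancilla. Let $\psi$ be a unit vector with marginals $\rho_j$ on $P_j$, and write $\langle a\rangle=\langle\psi,a\psi\rangle$. Positive invertible operators $\sigma_j$ on $P_j$ are \emph{adapted} to $\psi$ if
\[
[\sigma_j,\rho_j]=0,\qquad\sigma_j\ge\rho_j,\qquad\Tr\sigma_j\le2 .
\]
For $z\in\mathbb C^K$ put $T(z)=\sigma_K^{z_K}\cdots\sigma_1^{z_1}$. A scalar $z$ stands for $(z,\dots,z)$.

\begin{lemma}\label{lem:conj}
Let the $\sigma_j$ be adapted to $\psi$, and let $a$ be supported in a finite set $Z$ of sites. Put $F_a(z)=\langle T(z)aT(z)^{-1}\rangle$, and let $|z|_Z$ be the sum of $|z_j|$ over those $j$ for which $P_j$ splits $Z$. Then $F_a$ depends only on these $z_j$, and $|F_a(z)|\le C\|a\|$ if $|Z||z|_Z\le1/2$. If $a=a^*$, $z$ is real and $|Z||z|_Z\le1/4$, then
\[
|\re F_a(z)-\langle a\rangle|\le C\|a\|\,|Z|^2|z|_Z^2 .
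\]
\end{lemma}

\begin{proof}
Factors with $P_j\cap Z=\emptyset$ commute with $a$. Factors with $P_j\supset Z$ can be removed one at a time, starting from the outermost, because $\sigma_j$ commutes with $\rho_j$. For imaginary $z$ we have $|F_a(z)|\le\|a\|$.

Now let $\re z_j=1/2$, with the other variables imaginary. The outer factors replace $\psi$ by a vector with the same marginal $\rho_j$. The inner factors replace $a$ by an operator of the same norm on $P_j\cup Z$. Expand this operator in matrix units on $Z\setminus P_j$. By the Schmidt decomposition, each of the at most $d^{2|Z|}$ terms contributes $\Tr(\rho_j^{1/2}\sigma_j^{z_j}a'\sigma_j^{-z_j}\rho_j^{1/2}a'')$ with $\|a'\|\le\|a\|$ and $\|a''\|\le1$. This has modulus at most
\[
\|\rho_j^{1/2}\sigma_j^{1/2}\|_1\,\|a\|\,\|\sigma_j^{-1/2}\rho_j^{1/2}\|\le2\|a\|.
\]
The case $\re z_j=-1/2$ is symmetric.

By the three-lines theorem, $x\mapsto\log\sup_y|F_a(x+iy)|$ is convex. Hence $|F_a(z)|\le\|a\|(2d^{2|Z|})^{2|z|_Z}$ for $|z|_Z\le1/2$, which gives the first bound. For $a=a^*$ and real $z$ we have $\overline{F_a(z)}=F_a(-z)$. So $\re F_a$ is even, and Cauchy's estimate gives the second bound.
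\end{proof}

Let $\sR$ be an ancilla outside $P_K$, possibly trivial. For a vector $\xi$ with marginal $\mu_\xi$ on $\sR$ and $0<q\le2$, put $\|\xi\|_q=(\Tr\mu_\xi^{q/2})^{1/q}$. This is the Schatten quasi-norm of $\xi$, regarded as a matrix. For $0<\epsilon\le1/\dim P_K$, let $\mathcal S_\epsilon$ be the compact set of tuples $(\sigma_j)$ for which each $\sigma_j-\epsilon$ is a density matrix on $P_j$.

\begin{lemma}\label{lem:opt}
Let $s_j>0$, and let $\Theta$ be a vector with $\mu_\Theta$ invertible. Suppose that $(\sigma_j)\in\mathcal S_\epsilon$ maximizes $\|T(s)\Theta\|_q$, and put $\xi=T(s)\Theta$. Then $(\sigma_j)$ is adapted to the unit vector $\psi$ proportional to $\mu_\xi^{(q-2)/4}\xi$.
\end{lemma}

\begin{proof}
Under a variation $\dot T$, the derivative of $\log\|T\Theta\|_q$ is $\re\langle\dot TT^{-1}\rangle$. Suppose that $[\sigma_i,\rho_i]=0$ for all $i>j$, and vary $L=\sigma_j^{s_j}$. The outer factors drop out as before, so the derivative is $\re\Tr(\rho_j\dot LL^{-1})$. It vanishes for $\dot L=i[B,L]$ with $B=B^*$. Hence $L^{-1}\rho_jL$ is self-adjoint, that is, $\rho_j$ commutes with $L^2$ and so with $\sigma_j$.

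Let $p_a$ and $\varsigma_a$ be the eigenvalues of $\rho_j$ and $\sigma_j$ in a common eigenbasis. Diagonal variations give a number $\nu$ with $p_a/\varsigma_a\le\nu$, with equality whenever $\varsigma_a>\epsilon$. Then $\nu=\sum_a(\varsigma_a-\epsilon)p_a/\varsigma_a\le1$, so $\sigma_j\ge\rho_j$.
\end{proof}

We apply these lemmas to $H$ and to an auxiliary Hamiltonian. Each is a sum of terms $h_\alpha$, shifted so that the ground energy is zero. If $G$ is local and invertible, and the unit vector $\psi$ is obtained by applying $G$ to the product of the ground vector and an ancilla vector, then $GHG^{-1}\psi=0$. Therefore
\begin{equation}\label{eq:energy}
\langle H\rangle=\sum_\alpha\re\big(\langle h_\alpha\rangle-\langle Gh_\alpha G^{-1}\rangle\big).
\end{equation}

For a finite set $U$ and a given $t>0$, let $\Pi_U$ be the spectral projection of the ground state marginal $\rho_U$ for the interval $[e^{-S(U)-t},e^{-S(U)+t}]$. Its rank is at most $e^{S(U)+t}$. The next estimate is from \cite{OAI}; see also \cite{AHS}.

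\begin{lemma}\label{lem:conc}
Suppose that $U$ splits the supports of at most $m$ terms, each with norm at most $C$ and at most $\nu$ sites, where $m,\nu\ge1$. Put $V=m\nu^2$. Then $\|(1-\Pi_U)\Omega\|\le Ce^{-ct/\sqrt V}$.
\end{lemma}

\begin{proof}
Let $|u|\le c/\sqrt V$, and let $\psi$ be the unit vector proportional to $\rho_U^u\Omega$. Let $\sigma$ equal the marginal of $\psi$ on its support, and a small positive constant on its kernel. Then $\sigma$ is adapted to $\psi$, and $\psi$ is proportional to $\sigma^{u/(1+2u)}\Omega$. By \eqref{eq:energy}, Lemma~\ref{lem:conj} and the gap, $|\langle\psi,\Omega\rangle|^2\ge1-CVu^2$. With $f(u)=\log\Tr\rho_U^{1+u}$, this says $f(2u)\le2f(u)+CVu^2$. Repeated halving of $u$ gives $f(u)\le-uS(U)+CVu^2$. Now apply Markov's inequality with $u=\pm c/\sqrt V$.
\end{proof}

\subsection{A bound below the volume}\label{sec:sub}

The following argument is that of \cite[Section~3]{OAI}, carried out in the GNS representation.

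\begin{proposition}\label{prop:sub}
There is $\delta\in(0,1)$ such that $S(X)\le Cr^{2-\delta}$ for all rectangles $X$ with sides at most $r$.
\end{proposition}

\begin{proof}
Let $b$ be a large integer and let $X$ be a square of side $r$, with $r$ large compared to $b$. Put $a_j=r+(2R_0+1)j$, and let $K$ be the largest index with $a_K\le br$. Put $P_j=X^{+a_j}$ and $U_j=P_j\setminus X$. Choose $s_j$ proportional to $1/a_j$ with $\sum_js_j=1$, and take $t=r$. For $k\le K$, let $N_k$ be the maximum over $\mathcal S_\epsilon$ of $\|\sigma_k^{s_k}\cdots\sigma_1^{s_1}\Omega\|$, with $N_0=1$.

Each $h_x$ is split by at most one cut. By \eqref{eq:energy} and Lemmas~\ref{lem:conj} and~\ref{lem:opt}, the normalized maximizer $\psi$ has energy at most $C\sum_ja_js_j^2\le C/\log b$. Fix $b$ so that this is at most $\gamma/100$. Then $|\langle\Pi_{P_k}\Omega,\psi\rangle|\ge1/2$ by Lemma~\ref{lem:conc}. H\"older's inequality gives
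\[
N_k\le2\|\sigma_k^{s_k}\Pi_{P_k}\Omega\|\,N_{k-1}\le4e^{-s_k(S(P_k)-t)}N_{k-1}.
\]
So $\log N_K\le-\sum_js_jS(P_j)+Cr$.

For a lower bound, Lemma~\ref{lem:conc} gives $\|\Pi_X\Pi_{U_K}\cdots\Pi_{U_1}\Omega\|\ge1/2$. Hence some rank-one projection $p\le\Pi_X$ on $X$ satisfies $\|p\,\Pi_{U_K}\cdots\Pi_{U_1}\Omega\|\ge\frac12e^{-(S(X)+t)/2}$. Take $\sigma_j=\epsilon+p\otimes\Pi_{U_j}/\Tr\Pi_{U_j}$ and let $\epsilon\to0$. Comparison with the upper bound yields
\[
S(X|U_K)\le\sum_js_j\big(S(P_j)-S(U_j)\big)\le\tfrac12S(X)+Cr .
\]

Let $\bar S(r)$ be the supremum of the entropies of squares of side $r$, and put $B=2b+1$. The set $X^{+br}\setminus X$ contains $U_K$ and consists of $B^2-1$ such squares. Therefore $\bar S(Br)\le(B^2-\frac12)\bar S(r)+Cr$. Define $\delta$ by $B^{2-\delta}=B^2-\frac12$. Then $\bar S(B^k)\le CB^{k(2-\delta)}$. Finally, a rectangle with sides at most $r$ can be tiled by squares of sides $B^k\le r$, with at most $CrB^{-k}$ squares for each $k$. Subadditivity completes the proof.
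\end{proof}

\subsection{An auxiliary Hamiltonian and a counterterm}\label{sec:aux}

Filters confined to a thin collar cost too much energy for the gap to be of use. Most of this cost comes from short-range entanglement across the cuts. We now construct an operator that cancels it.

\begin{setting}\label{set}
Let $X$ be a rectangle with sides at most $r$, containing the origin. For $\kappa>0$ put
\[
\lambda=\lfloor r^\kappa\rfloor,\quad w=\lceil r^{1-\kappa}\rceil,\quad K=\lfloor w/(10\lambda)\rfloor,\quad s=\lambda/K,
\]
\[
M=\lambda^{\lceil30/\delta\rceil},\quad L=M^3,\quad\eta=\lambda^{-13}.
\]
Note that $s\le C\lambda^3/r$. We write $\poly$ for a bound $C\lambda^a$ whose exponent $a$ depends only on $\delta$. Finitely many such bounds occur below, and we fix $\kappa$ so small that all of them are $O(r^{1/20})$. A quantity is \emph{negligible} if it is $O(r^{-N})$ for every $N$. We take $r$ large.

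Divide $\ZZ^2$ into $L\times L$ \emph{boxes}, and each box into $M\times M$ \emph{windows}. Let $\mathcal B$ be the set of boxes meeting $X^{+w}$. Let $Q_x$ be the ball around $x$ of radius $\lambda$ if $|x|\le8r$, and of radius $\lfloor|x|/2\rfloor$ otherwise.
\end{setting}

\emph{Positive terms.} Let $f$ be a real Schwartz function with integral $1$ and Fourier transform supported in $(-\gamma,\gamma)$. Following \cite[Appendix~D]{Ki}, put
\[
v_x=\int f(t)\,\tau_t\big(h_x-\omega(h_x)\big)\,dt .
\]
Then $v_x\Omega=0$. By the Lieb--Robinson bound, $v_x$ can be approximated on balls around $x$ with an error that decays faster than any power of the radius. For local $a$ we have $\sum_x[v_x,a]=\int f(t)\,\tau_t([H,\tau_{-t}(a)])\,dt=[H,a]$. Hence $\sum_x|v_x|\ge\sum_xv_x=H$ as forms on the vectors $a\Omega$ with $a$ local.

Let $k_x$ be the absolute value of a self-adjoint approximant of $v_x$ supported in $Q_x$. Since $\||v|-|v'|\|\le\|v^2-v'^2\|^{1/2}$, the sum $\sum_x\|k_x-|v_x|\|$ is negligible.

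\emph{Terms that detect the local state.} The exponential clustering theorem \cite{HK,NS} states that
\[
|\omega(aa')-\omega(a)\omega(a')|\le C|Z|\,\|a\|\|a'\|\,e^{-c\dist(Z,Z')}
\]
if $a$ and $a'$ are supported in $Z$ and $Z'$. Let $B$ be a box. Expanding in matrix units on $B$, we see that $\omega$ is negligibly close to a product between $B$ and the complement of $B^{+L^3}$. By Uhlmann's theorem there is an isometry $\mathsf V$ from the space of $B^{+L^3}\setminus B$ into a product $\sH_1\otimes\sH_2$ such that $\mathsf V\Omega$ is negligibly close to $\chi\otimes\chi'$. Here $\chi\in\sH_B\otimes\sH_1$ purifies $\omega_B$. Put $O_B=1-\mathsf V^*(|\chi\rangle\langle\chi|\otimes1)\mathsf V$. Then $0\le O_B\le1$, the number $\omega(O_B)$ is negligible, and the marginal of any unit vector $\psi$ satisfies
\begin{equation}\label{eq:detect}
\|\psi_B-\omega_B\|_1\le2\langle O_B\rangle^{1/2}.
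\end{equation}

\emph{The Hamiltonian.} Let $D=[-3r,3r]^2$. Let $\widetilde H$ be the compression of
\[
\sum_xk_x+\lambda^{-A}\sum_{B\in\mathcal B}O_B
\]
to the finite-dimensional space $\cA_D\Omega=\sH_D\otimes\sK_0$. The exponent $A=A(\delta)$ is fixed below. The terms that meet $[-2r,2r]^2$ lie in $\cA_D$. The other terms still commute with $\cA_{[-2r,2r]^2}$ after compression.

Up to negligible errors, $\widetilde H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$ and $\langle\Omega,\widetilde H\Omega\rangle=0$. So $\widetilde H$ has a negligible ground energy $E_0\ge0$, a gap at least $\gamma/2$, and a ground vector $\tO$ negligibly close to $\Omega$.

\emph{The cuts.} For a window $W$ put $\Phi_W(P)=S(P\cap W)-S(W\setminus P)$, computed in $\omega$. If $\sx\subset P\cap W$, then
\begin{equation}\label{eq:Phi}
\Phi_W(P)-\Phi_W(P\setminus\sx)=S\big(\sx\,|\,(P\cap W)\setminus\sx\big)+S(\sx\,|\,W\setminus P)\ge0 .
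\end{equation}
So $\Phi_W$ is monotone, with values in $[-S(W),S(W)]$.

Start from $P_j=P_j^0:=X^{+10\lambda j}$ for $1\le j\le K$. Suppose that some $Q_x$ lies in a window $W$, is split by $P_j^0$, and satisfies $\Phi_W(P_j)-\Phi_W(P_j\setminus Q_x)>\eta$. Then replace $P_j$ by $P_j\setminus Q_x$. Repeat until no such $j$ and $x$ remain. The final cuts satisfy
\[
X^{+(10j-2)\lambda}\subset P_j\subset P_j^0,
\]
so each $Q_x$ is split by at most one of them.

For a fixed $W$, the intervals $[\Phi_W(P_j),\Phi_W(P_j^0)]$ have disjoint interiors. Hence at most $2S(W)/\eta\le CM^{2-\delta}/\eta$ balls are removed inside $W$. A ball that is split by $P_j$ but not by $P_j^0$ meets a removed ball. The number of such balls, for all $j$ together, is therefore at most
\begin{equation}\label{eq:few}
C\lambda^2r^2M^{-\delta}/\eta .
\end{equation}

\emph{The counterterm.} For $B\in\mathcal B$ and $1\le i\le K-M$, define the \emph{strip} $Y_{i,B}=(P_{i+M}\setminus P_i)\cap B$. For a nonempty strip $Y$ put $\mathsf K_Y=-\log(\omega_Y+e^{-L^3})$, and define
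\[
\Gamma_B=\frac12\sum_{\text{strips }Y\subset B}\big(\mathsf K_Y-\omega(\mathsf K_Y)\big),\qquad\Gamma=\sum_{B\in\mathcal B}\Gamma_B .
\]
The $\Gamma_B$ have disjoint supports and satisfy $\|\Gamma_B\|\le\poly$.

\subsection{Cancellation of the energy cost}

Add two finite-dimensional ancillas $\sE$ and $\sR$. The filters now act on $P_j\sE$. In this subsection we write $P_j$ for $P_j\sE$.

\begin{proposition}\label{prop:cancel}
Let $0<u\le s$, and let $\psi=T(u)e^{u\Gamma}(\tO\otimes\beta)$ be a unit vector, where $\beta$ is a vector of the ancillas. Suppose that $(\sigma_j)\in\mathcal S_\epsilon$ is adapted to $\psi$. If $\epsilon$ is small enough, depending only on $r$ and the dimensions of the ancillas, then
\[
\text{\rm(i)}\ \ \sum_{B\in\mathcal B}\|\psi_B-\omega_B\|_1\le r\,\poly,\qquad\qquad\text{\rm(ii)}\ \ \langle\widetilde H-E_0\rangle\le C\lambda^{-5}.
\]
Statement {\rm(i)} also holds when $T(u)$ is replaced by $1$.
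\end{proposition}

\begin{proof}
\step1 Only the $O(r^2)$ terms that meet a box of $\mathcal B$ contribute to \eqref{eq:energy}. For $a=k_x$ or $a=O_B$ among them, put
\[
g_a(z)=\big\langle T(z)e^{z\Gamma}ae^{-z\Gamma}T(z)^{-1}\big\rangle .
\]
The operator $e^{z\Gamma}ae^{-z\Gamma}$ is supported in a set of diameter $\poly$, which is split by at most $\poly$ cuts. By Lemma~\ref{lem:conj}, $|g_a(z)|\le C$ for $|z|\le1/\poly$. Moreover $\overline{g_a(z)}=g_a(-z)$ for real $z$. Hence
\begin{equation}\label{eq:taylor}
\langle a\rangle-\re g_a(u)=-\tfrac12u^2g_a''(0)+O(u^4\poly),\qquad|g_a''(0)|\le\poly .
\end{equation}
These bounds do not involve $A$, and $u^2r^2\le C\lambda^6$. We fix $A$ so that the terms $\lambda^{-A}O_B$ contribute at most $C\lambda^{-5}$ to \eqref{eq:energy}.

Now \eqref{eq:energy} gives $\langle\widetilde H\rangle\le\poly$. All terms of $\widetilde H$ are positive, so
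\[
\sum_x\langle k_x\rangle+\sum_B\langle O_B\rangle\le\poly .
\]
Statement (i) follows from \eqref{eq:detect} and the Cauchy--Schwarz inequality. The same argument applies without filters.

Call $x$ \emph{regular} if $\langle k_x\rangle\le1/r$ and $\langle O_B\rangle\le1/r$ for all $B\in\mathcal B$ meeting $Q_x$. At most $r\,\poly$ sites are not regular. These sites and the remainders in \eqref{eq:taylor} contribute at most $\poly/r$ to \eqref{eq:energy}.

\step2 Fix a regular $x$. Put $Z=Q_x$, $k=k_x$ and $b=k^{1/2}$, so that $\|b\psi\|\le r^{-1/2}$. Let $\hat Z$ be the union of the boxes meeting $Z$, and let $\Gamma'$ be the sum of the corresponding $\Gamma_B$. We write $\approx$ for equality up to $r^{-1/4}\poly$.

For a subsystem $U$ put $\zeta_U=-(\log\rho_U)\psi$, where $\rho_U$ is the marginal of $\psi$. Note that $\zeta_U=\zeta_{U^c}$. If a cut $P_j$ splits $Z$, put $y=\zeta_{P_j}-\zeta_{P_j\setminus Z}$. Otherwise put $y=0$. We claim that
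\begin{equation}\label{eq:square}
-\tfrac12g_k''(0)\approx\|b(y-\Gamma'\psi)\|^2 .
\end{equation}

With $\mathcal L_i=\log\sigma_i$, Lemma~\ref{lem:conj} gives
\[
\tfrac12g_k''(0)=\tfrac12\langle[\mathcal L_j,[\mathcal L_j,k]]\rangle+\sum_i\langle[\mathcal L_i,[\Gamma',k]]\rangle+\tfrac12\langle[\Gamma',[\Gamma',k]]\rangle .
\]
The first term is absent if no cut splits $Z$, and the sum runs over the cuts that split $\hat Z$. The $\sigma_i$ enter only through the vectors $\mathcal L_i\psi$ and $\mathcal L_i^2\psi$. Since $\sigma_i-\rho_{P_i}\ge0$ commutes with $\rho_{P_i}$ and has trace $\epsilon\dim P_i$, we may replace $\sigma_i$ by $\rho_{P_i}$ in these vectors. The error tends to zero uniformly as $\epsilon\to0$.

The first term is then the coefficient of $z^2$ in $\langle F(-\bar z),kF(z)\rangle$, where $F(z)=\rho_{P_j\setminus Z}^z\rho_{P_j}^{-z}\psi$. By Lemma~\ref{lem:app}(a) it equals
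\[
\re\langle F''(0),k\psi\rangle-\|by\|^2\approx-\|by\|^2 .
\]
The third term equals $\re\langle\Gamma'^2\psi,k\psi\rangle-\|b\Gamma'\psi\|^2\approx-\|b\Gamma'\psi\|^2$.

For the sum, note that $a=[\Gamma',k]$ is skew-adjoint and supported in $\hat Z$. Thus $\re\langle\zeta_U,a\psi\rangle=0$ whenever $U$ does not split $\hat Z$. Take $U_i=P_i\cup\hat Z$ if $Z\subset P_i$, and $U_i=P_i\setminus\hat Z$ otherwise. Then $\|\zeta_{P_i}-\zeta_{U_i}\|\le\poly$ by Lemma~\ref{lem:app}(a), and
\[
\langle[\mathcal L_i,a]\rangle\approx-2\re\langle\zeta_{P_i}-\zeta_{U_i},a\psi\rangle\approx2\re\langle b(\zeta_{P_i}-\zeta_{U_i}),b\Gamma'\psi\rangle .
\]
By Lemma~\ref{lem:app}(b), the vector $b(\zeta_{P_i}-\zeta_{U_i})$ is $\approx by$ if $i=j$, and $\approx0$ otherwise. Adding the three terms proves \eqref{eq:square}.

\step3 By regularity, \eqref{eq:detect} and Lemma~\ref{lem:app}(d), we have $\mathsf K_Y\psi\approx\zeta_Y$ for all strips $Y\subset\hat Z$. Hence
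\[
b\Gamma'\psi\approx\tfrac12\sum_{Y\subset\hat Z}b\zeta_Y .
\]
Let $U\subset\hat Z$ be any set that does not split $Z$. Then $k$ commutes with $\rho_U$ or with $\rho_{U^c}$, so $\|b\zeta_U\|^2=\langle(\log\rho_U)^2\psi,k\psi\rangle$. It follows that $b\zeta_U\approx0$. So only the strips that split $Z$ matter. For such a strip, $b\zeta_Y\approx b(\zeta_Y-\zeta_{Y\setminus Z})$, which has norm at most $C\lambda^2$. Also $\|y\|\le C\lambda^2$.

We now bound the right-hand side of \eqref{eq:square}, up to the errors $\approx$, in four cases.

\emph{Case 1: $Z$ meets more than one box.} There are $O(r^2\lambda/L)$ such $x$. At most $CM$ strips meet $Z$, so the bound is $CM^2\lambda^4$.

\emph{Case 2: $Z$ lies in one box and no cut splits it.} Then no strip splits it, and the bound is $0$.

\emph{Case 3: $Z$ lies in one box, $P_j$ splits it, and one of the following holds:}
\begin{itemize}
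\item $Z$ lies in no window, which happens for $O(r^2\lambda/M)$ sites;
\item $j\le M$ or $j>K-M$, which happens for at most $r\,\poly$ sites;
\item $P_j^0$ does not split $Z$, which is counted by \eqref{eq:few}.
\end{itemize}
At most two strips split $Z$, so the bound is $C\lambda^4$.

\emph{Case 4: all other $x$.} Now $Z$ lies in a window $W$ of a box $B$, and is split by both $P=P_j$ and $P_j^0$. The strips that split $Z$ are $Y^-=Y_{j-M,B}\supset P\cap W$ and $Y^+=Y_{j,B}\supset W\setminus P$. Put $\sx=Z\cap P$. By the construction of the cuts, the quantity \eqref{eq:Phi} is at most $\eta$ in the state $\omega$. By regularity and \eqref{eq:cont}, it is at most $2\eta$ in the state $\psi$. Strong subadditivity and purity then give, in the state $\psi$,
\[
S(\sx|Y^-\setminus\sx)-S(\sx|P\setminus\sx)\le2\eta,\qquad S(\sx|Y^+)-S(\sx|P^c)\le2\eta .
\]
By Lemma~\ref{lem:app}(c), both $\zeta_{Y^-}-\zeta_{Y^-\setminus\sx}$ and $\zeta_{Y^+}-\zeta_{Y^+\cup\sx}$ lie within $C\lambda\sqrt\eta$ of
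\[
y=\zeta_P-\zeta_{P\setminus\sx}=\zeta_{P^c}-\zeta_{P^c\cup\sx}.
\]
Neither $Y^-\setminus\sx$ nor $Y^+\cup\sx$ splits $Z$. So both $b\zeta_{Y^\pm}$ lie within $C\lambda\sqrt\eta$ of $by$, and the bound is $C\lambda^2\eta$.

Summing over $x$ and using $u^2r^2\le C\lambda^6$, we obtain
\[
\langle\widetilde H-E_0\rangle\le C\Big(\lambda^{-5}+\frac{\lambda^{11}M^2}{L}+\frac{\lambda^{11}}M+\frac{\lambda^{12}}{M^\delta\eta}+\lambda^8\eta\Big)+r^{-1/4}\poly\le C\lambda^{-5}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:collar}}

Call $\theta\in(0,1)$ \emph{admissible} if $S(X)\le C_\theta r^{1+\theta}$ for all $r$ and all rectangles with sides at most $r$. By Proposition~\ref{prop:sub}, $1-\delta$ is admissible. We show that every admissible $\theta$ satisfies
\begin{equation}\label{eq:gain}
I\big(X:(X^{+w})^c\big)\le Cr^{1+\theta}/\lambda ,
\end{equation}
where constants may now depend on $\theta$.

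This implies the theorem. Indeed, $U=X^{+w}\setminus X$ is a disjoint union of $O(r/w)$ rectangles with sides at most $w$. By purity,
\[
2S(X)=I\big(X:(X^{+w})^c\big)+I(X:U)\le Cr^{1+\theta-\kappa}+2S(U)\le Cr^{1+(1-\kappa)\theta}.
\]
So $(1-\kappa)\theta$ is admissible as well. After finitely many iterations we find that $\kappa/2$ is admissible, and \eqref{eq:gain} for $\theta=\kappa/2$ is the second assertion.

\begin{proof}[Proof of \eqref{eq:gain}]
We may assume that $r$ is large, and we use Setting~\ref{set}. The entropies of $\Omega$ and $\tO$ on subsets of $D$ differ negligibly, so we work with $\tO$. Put $U_j=P_j\setminus X$ and $t=r^{3/4}$. Each of $X$, $P_j$, $U_j$ splits at most $r\,\poly$ terms of $\widetilde H$. By Lemma~\ref{lem:conc}, the corresponding projections $\Pi$ satisfy $\|(1-\Pi)\tO\|\le Ce^{-r^{1/5}}$. Since $|P_j^0\setminus P_j|\le Cr\lambda$, we have $S(P_j)\le C(r^{1+\theta}+r\lambda)$.

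Let $\sE$ and $\sR$ be copies of the range of $\Pi_X$, whose dimension $n$ is at most $e^{S(X)+t}$. Let $\Upsilon$ be a maximally entangled vector of $\sE\sR$. For $0\le u\le s$ define
\[
N(u)=\max_{\mathcal S_\epsilon}\big\|T(u)e^{u\Gamma}(\tO\otimes\Upsilon)\big\|_{q(u)},\qquad\frac1{q(u)}=\frac12+Ku .
\]
Then $N(0)=1$. We estimate $N(s)$ from both sides.

\step1 \emph{Upper bound.} The function $\log N$ is a maximum of smooth functions over a compact set. So it is Lipschitz, and almost everywhere its derivative is the partial derivative at a maximizer. Let $\psi$ be the vector of Lemma~\ref{lem:opt}. It has the form required in Proposition~\ref{prop:cancel}, and its marginal on $\sR$ is proportional to $\mu_\xi^{q/2}$. Differentiating in $T$, in $q$ and in $e^{u\Gamma}$ gives
\[
(\log N)'(u)=\sum_j\langle\log\sigma_j\rangle+K\,S(\sR)_\psi+\re\langle T(u)\Gamma T(u)^{-1}\rangle .
\]
The last term is at most $r\,\poly$, by Lemma~\ref{lem:conj} and Proposition~\ref{prop:cancel}(i). Positivity of relative entropy gives $\langle\log\sigma_j\rangle\le-S(P_j\sE)_\psi+\log2$.

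By Proposition~\ref{prop:cancel}(ii) and the gap, $\psi$ is within $C\lambda^{-5/2}$ of $\tO\otimes\beta'$ for some unit vector $\beta'$. Let $\psi'$ be the normalization of $\Pi_{P_j}\psi$. Concavity of the entropy of the complementary system gives $S(P_j\sE)_\psi\ge\|\Pi_{P_j}\psi\|^2S(P_j\sE)_{\psi'}$. The vector $\psi'$ is within $C\lambda^{-5/2}$ of the normalization of $\Pi_{P_j}\tO\otimes\beta'$. The entropy of the latter on $P_j\sE$ is at least $S(P_j)-t-1+S(\sR)_{\beta'}$. Both marginals are supported on a subspace of dimension at most $e^{S(P_j)+t}n$. Applying \eqref{eq:cont} on this subspace and on $\sR$, we find
\[
S(P_j\sE)_\psi-S(\sR)_\psi\ge S(P_j)-Cr^{1+\theta}/\lambda .
\]
Integrating over $u$ and using $Ks=\lambda$,
\begin{equation}\label{eq:upper}
\log N(s)\le-s\sum_jS(P_j)+Cr^{1+\theta}.
\end{equation}

\step2 \emph{Lower bound.} Put $\Theta=e^{s\Gamma}\tO$. By Proposition~\ref{prop:cancel}(i) without filters, the derivative of $\log\|e^{u\Gamma}\tO\|$ is at most $r\,\poly$. So $\|\Theta\|\le e^{\poly}$. By Jensen's inequality, $\langle\tO,\Theta\rangle\ge3/4$. Therefore the vector $\xi=\Pi_{U_K}\cdots\Pi_{U_1}\Pi_X\Theta$ satisfies
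\[
|\langle\Pi_X\tO,\xi\rangle|=|\langle\Pi_X\Pi_{U_1}\cdots\Pi_{U_K}\tO,\Theta\rangle|\ge\tfrac12 .
\]
Regard these vectors as matrices between $X$ and the rest of the system. The operator norm of $\Pi_X\tO$ is at most $e^{-(S(X)-t)/2}$, so $\|\xi\|_1\ge\frac12e^{(S(X)-t)/2}$. For $1/q=\frac12+\lambda$, H\"older's inequality gives $\|\xi\|_1^{2\lambda}\le\|\xi\|_q\|\xi\|_2^{2\lambda-1}$. Hence
\[
\log\|\xi\|_q\ge\lambda(S(X)-t)-\poly .
\]

Let $p$ be the projection onto the maximally entangled vector of $\operatorname{ran}\Pi_X\otimes\sE$, and take $\sigma_j=\epsilon+p\otimes\Pi_{U_j}/\Tr\Pi_{U_j}$. Applying $p$ to $\Theta\otimes\Upsilon$ transfers the content of $X$ to $\sR$, with amplitude $1/n$. So
\begin{equation}\label{eq:lower}
\liminf_{\epsilon\to0}\log N(s)\ge-\log n-s\sum_j\big(S(U_j)+t\big)+\lambda(S(X)-t)-\poly .
\end{equation}

\step3 Comparing \eqref{eq:upper} and \eqref{eq:lower}, we obtain
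\[
s\sum_j\big(S(X)+S(P_j)-S(U_j)\big)\le Cr^{1+\theta}.
\]
By purity, the $j$th summand equals $I(X:P_j^c)$, which is at least $I(X:(X^{+w})^c)$. Since $Ks=\lambda$, this proves \eqref{eq:gain}.
\end{proof}

\section{Proof of the sufficient condition}\label{sec:proof}

Put $\alpha=1-\kappa/2$. We first show that two regions which touch only at finitely many points have bounded mutual information, whatever their size. We then express $\Delta_X(\Lambda)$ through such quantities.

\subsection{Enlarging and shrinking a pair of regions}

The first lemma adapts the two-colouring argument of Bravyi, Poulin and Terhal \cite{BPT}; compare also \cite{OAI}.

\begin{lemma}\label{lem:ext}
Divide $\ZZ^2$ into squares of side $h$. Let $A$ and $F$ be disjoint unions of such squares, one finite and the other cofinite. Let $E\not\subset A$ be a square such that neither $E$ nor any of its eight neighbours lies in $F$. Then
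\[
I(A\cup E:F)\le I(A:F)+Ch^\alpha .
\]
\end{lemma}

\begin{proof}
Put $g=\lceil h^{1-\kappa}\rceil$. We may assume that $10g\le h$, since otherwise $h$ is bounded. Consider each square that shares a side with $E$ and does not lie in $A$. Let $V_i$ be its intersection with $E^{+g}$, shortened by $2g$ at both ends. Then $V_i^{+g}$ avoids $A$, $F$ and the other $V_{i'}$. Put $V=\bigcup_iV_i$.

The remainder $Z=E^{+g}\setminus(A\cup E\cup V)$ consists of at most twelve rectangles with sides at most $2g$. By Theorem~\ref{thm:collar}, $S(Z)\le Ch^\alpha$. The chain rule gives
\[
I(A\cup E:F)\le I(A:F)+I(V:F|A)+I(Z:F|AV)+I(E:F|AVZ).
\]
The second term is at most $\sum_iI(V_i:(V_i^{+g})^c)$, and the third is at most $2S(Z)$. Let $B$ be the complement of $A\cup E^{+g}\cup F$. By purity, the fourth term equals $I(E:F|B)\le I(E:(E^{+g})^c)$. Theorem~\ref{thm:collar} bounds each of these by $Ch^\alpha$.
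\end{proof}

The second lemma is a version of the amplification step in \cite{OAI}. We prove it with a Gaussian filter, in the manner of \cite{Ha}, applied to two copies of the system.

\begin{lemma}\label{lem:amp}
Let $A'\subset A$ be finite and $F'\subset F$ cofinite, with $A\cap F=\emptyset$. Put $m_y=\dist(y,A^c)$ for $y\in A'$ and $m_y=\dist(y,F^c)$ for $y\in F'$. Then
\[
\|\omega_{A'F'}-\omega_{A'}\otimes\omega_{F'}\|\le Ce^{2I(A:F)}\sum_{y\in A'\cup F'}e^{-cm_y}.
\]
\end{lemma}

\begin{proof}
Put $B=(A\cup F)^c$ and $I=I(A:F)$. The root fidelity of $\omega_{AF}$ and $\omega_A\otimes\omega_F$ is at least $e^{-I/2}$. By Uhlmann's theorem there is an isometry $\mathsf V:\sH_B\to\sH_1\otimes\sH_2$ such that $\mathsf V\Omega$ has overlap at least $e^{-I/2}$ with a product vector between $A1$ and $2F$. So its marginal $\rho$ on $A1$ satisfies $\Tr\rho^2\ge e^{-2I}$.

Take two copies of the system, with terms $h_x\otimes1+1\otimes h_x$ and ground vector $\Omega_2=\Omega\otimes\Omega$. The gap is still $\gamma$. Let $\mathsf F_P$ exchange the two copies of $P$. The self-adjoint contraction
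\[
U=\mathsf F_A\cdot(\mathsf V\otimes\mathsf V)^*\mathsf F_1(\mathsf V\otimes\mathsf V)
\]
has expectation $p=\Tr\rho^2\ge e^{-2I}$. It commutes with $a\otimes1+1\otimes a$ whenever $a$ is supported in $A$ or in $F$.

Let $m=\min_ym_y$, and let $\bar U$ be the average of $\tau_t(U)$ with respect to a centred Gaussian of variance $m$. By the gap, $\|\bar U\Omega_2-p\Omega_2\|\le e^{-cm}$.

Let $\tau^0$ be the dynamics in which we keep only the terms supported in one of $A'$, $F'$ and $B'=(A'\cup F')^c$. It factorizes over these three sets and fixes $\mathsf F_{A'}$. So $\tau_t^0(U)$ is $\mathsf F_{A'}$ times an operator on $B'$. Each deleted term $h_x$ meets some $y\in A'\cup F'$. For $|t|\le cm$, the Lieb--Robinson bound shows that $\tau_t(h_x)$ is within $Ce^{-cm_y}$ of an operator supported in $A$ or in $F$. By Duhamel's formula and the Gaussian tail bound, there is an operator $W$ on the two copies of $B'$ with
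\[
\|\bar U-\mathsf F_{A'}W\|\le\epsilon:=C\sum_ye^{-cm_y}.
\]

Let $b$ be a contraction on the first copy of $A'F'$, and put $b'=\mathsf F_{A'}b\,\mathsf F_{A'}$. Then $\mathsf F_{A'}Wb=b'\mathsf F_{A'}W$, so $\|\bar Ub-b'\bar U\|\le2\epsilon$. Taking expectations in $\Omega_2$ and using $\bar U=\bar U^*$, we get $p\,|\omega(b)-(\omega_{A'}\otimes\omega_{F'})(b)|\le C\epsilon$.
\end{proof}

\subsection{Regions that touch at finitely many points}

Let $\cZ\subset\RR^2$ be a nonempty set of at most $n$ points, and put $\ell(y)=\dist(y,\cZ)$. For $0<\vartheta<1$, call two disjoint sets $A,F\subset\ZZ^2$ \emph{$\vartheta$-separated} if
\[
|y-y'|\ge\vartheta\big(\ell(y)+\ell(y')\big)\qquad\text{for all }y\in A,\ y'\in F .
\]

\begin{proposition}\label{prop:pinch}
If $A$ is finite, $F$ is finite or cofinite, and they are $\vartheta$-separated, then $I(A:F)\le C_{n,\vartheta}$.
\end{proposition}

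\begin{proof}
Constants may depend on $n$ and $\vartheta$. All sufficiently distant sites can be added to $F$ without violating the separation, so we may assume that $F$ is cofinite. For $a,u\ge1$ put
\[
R_u(y)=\tfrac\vartheta5\big(\ell(y)+\sqrt{u\,\ell(y)}\big),\qquad A_{a,u}=\bigcup_{y\in A,\ \ell(y)\ge a}\{y\}^{+R_u(y)},\qquad A_a=A_{a,a}.
\]
Define $F_{a,u}$ and $F_a$ in the same way, and put $I_a=I(A_a:F_a)$. For large $a$ the set $A_a$ is empty, so $I_a=0$. We claim that there is a constant $a_*\ge2$ such that
\begin{equation}\label{eq:step}
a\ge a_*\ \text{ and }\ I_{2a}\le1\quad\Longrightarrow\quad I_a\le I_{2a}+1/a .
\end{equation}
Descending along the scales $2^ka_*$, this gives $I_{a_*}\le1$. The sets $A\setminus A_{a_*}$ and $F\setminus F_{a_*}$ lie within distance $a_*$ of $\cZ$. Hence $I(A:F)\le1+Ca_*^2$, as required.

\step1 For $\ell(y)\ge a$ we have $R_{2a}(y)\le\vartheta\ell(y)/2$. So $A_{a,2a}$ and $F_{a,2a}$ are at distance at least $\vartheta a$. They differ from $A_{2a}$ and $F_{2a}$ only within distance $3a$ of $\cZ$. Divide $\ZZ^2$ into squares of side $h=\lfloor\vartheta a/50\rfloor$. Let $\bar A$ and $\bar F$ be the unions of the squares contained in $A_{a,2a}$ and $F_{a,2a}$, respectively. All but a bounded number of these squares lie in $A_{2a}$ or $F_{2a}$. Adding the others one at a time, Lemma~\ref{lem:ext} gives
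\[
I(\bar A:\bar F)\le1+Ca^\alpha .
\]

\step2 For $\ell(y)\ge a$ we have $R_{2a}(y)-h-R_a(y)\ge c\sqrt{a\,\ell(y)}$. So $A_a\subset\bar A$ and $F_a\subset\bar F$, and the depths in Lemma~\ref{lem:amp} satisfy $m_y\ge c(a+\sqrt{\ell(y)})$. That lemma shows that $\omega_{A_aF_a}$ is within $Ce^{Ca^\alpha-ca}$ of a product state. Since $\alpha<1$, this is at most $e^{-c'a}$ for large $a$.

\step3 Put $A''=A_a\cap A_{2a}$ and $F''=F_a\cap F_{2a}$. By the chain rule,
\[
I_a=I(A'':F'')+I(A_a\setminus A'':F''|A'')+I(A_a:F_a\setminus F''|F'').
\]
The first term is at most $I_{2a}$. The other two vanish in a product state. Each is a difference of two conditional entropies of a set with at most $Ca^2$ sites. By \eqref{eq:cont} and Step~2, they are at most $Ca^2e^{-c'a/2}$. This proves \eqref{eq:step}.
\end{proof}

\subsection{Finiteness of the index}

\begin{theorem}\label{thm:main}
For every $n\ge1$ there is $\beta_n<\infty$, depending only on $(n,d,R_0,J,\gamma)$, with the following property. For every gapped ground state and every region $\Lambda$ with $n$ edges,
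\[
\sup_X\Delta_X(\Lambda)\le\beta_n,\qquad\big[\cR(\Lambda^c)':\cR(\Lambda)\big]\le e^{\beta_n}.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:suff}, it suffices to prove the first inequality. Fix a finite set $X$ and a large non-integer $a$. Each edge contains exactly one point $z_i$ with $|z_i|_1=a$. Let $\cZ$ be the set of these points, and let $\ell_1(y)$ be the distance from $y$ to $\cZ$ in the $1$-norm. For $y\notin\cZ$ define
\[
f(y)=\frac{|y|_1-a}{\ell_1(y)}\in[-1,1].
\]
The triangle inequality gives
\begin{equation}\label{eq:lip}
|f(y)-f(y')|\le2|y-y'|_1/\ell_1(y).
\end{equation}
On the $i$th edge, $|y-z_i|_1=\big||y|_1-a\big|$ by monotonicity, so $|f|=1$ there. If $a$ is large, then $f\le-3/4$ on $X$ and on the bounded part of the boundary of $\Lambda$. Thus $|f|\ge3/4$ on the whole boundary of $\Lambda$, except at $\cZ$, where $f$ is not defined.

Partition $\ZZ^2$ into the five sets
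\[
N=\{f<-\tfrac12\},\qquad O=\{f>\tfrac12\},\qquad Q=\{|f|\le\tfrac12\}\setminus\Lambda,
\]
\[
G^-=\{-\tfrac12\le f<0\}\cap\Lambda,\qquad G^+=\{0\le f\le\tfrac12\}\cap\Lambda .
\]
The set $O$ is cofinite because $f\to1$ at infinity, and $X\subset N$. Put $G=G^-G^+$. We claim that each of the pairs
\[
(N,O),\qquad(G^+,NQ),\qquad(G^-,OQ)
\]
is $\frac1{33}$-separated. Let $y$ lie in the first set of a pair and $y'$ in the second. Either $|f(y)-f(y')|\ge1/2$, or $y\in G$ and $y'\in Q$. In the second case the segment from $y$ to $y'$ meets the boundary of $\Lambda$. In both cases \eqref{eq:lip} gives $|y-y'|_1\ge\ell_1(y)/8$. So $\ell(y)\le16|y-y'|$ and $\ell(y')\le17|y-y'|$, which proves the claim.

Take $D=O^c$ in \eqref{eq:Delta}. The conditioning set is the union of $G$ and a subset of $N\setminus X$. So the chain rule and purity give
\[
\Delta_X(\Lambda)\le I(N:O|G)=S(NQ)+S(OQ)-S(G)-S(Q).
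\]
For any partition $A_1,A_2,A_3,A_4$ of a pure state,
\[
S(A_1)+S(A_3)-S(A_2)-S(A_4)=I(A_1:A_3)-I(A_2:A_4)\le I(A_1:A_3).
\]
Three applications of this inequality give
\begin{align*}
S(G^+)+S(NQ)-S(G^-)-S(O)&\le I(G^+:NQ),\\
S(G^-)+S(OQ)-S(G^+)-S(N)&\le I(G^-:OQ),\\
S(N)+S(O)-S(G)-S(Q)&\le I(N:O).
\end{align*}
The left-hand sides add up to $I(N:O|G)$. By Proposition~\ref{prop:pinch}, each right-hand side is at most $C_{n,1/33}$.
\end{proof}

\subsection{Stationary states}

A \emph{stationary random family of gapped ground states} is a Borel probability measure on the state space of $\cA$ with two properties. It is invariant under a finite-index group of lattice translations, and almost every $\omega$ is a gapped ground state of some interaction. The interaction and the gap may depend on $\omega$.

The idea of the proof is that a defect of Haag duality would recur at infinitely many translates of the apex, whereas Theorem~\ref{thm:main} bounds the total defect.

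\begin{theorem}\label{thm:stat}
In such a family, almost every $\omega$ has the following property. For every apex and axis, Haag duality holds for all but countably many half-angles. In particular, $\omega$ satisfies approximate Haag duality in the form \eqref{eq:AHD}.
\end{theorem}

\begin{proof}
\step1 Fix a cone $\Lambda$, a small $\varepsilon>0$ and a finite set $X$. Define
\[
\Xi(\omega)=S\big(X\,|\,\Lambda_\varepsilon\setminus X\big)+S\big(X\,|\,(\Lambda_{-\varepsilon})^c\setminus X\big).
\]
This is a Borel function of $\omega$, being an infimum of countably many continuous functions. We show that $\Xi\le0$ almost surely. The argument is the same for open and closed cones. So, after exchanging $\Lambda$ with its complement if necessary, we may assume that $\Lambda$ is convex.

Choose $v$ in the invariance group such that $-v$ points into the interior of $\Lambda_{-\varepsilon}$. For $i\ge1$ put
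\[
X_i=X+iv,\qquad P_i=\Lambda\cup(\Lambda_{-\varepsilon}+iv).
\]
Each $P_i$ differs from $\Lambda$ by a bounded set, and $\Lambda_{-\varepsilon}+iv\subset P_i\subset\Lambda_\varepsilon+iv$. Let $\omega_i$ be the translate of $\omega$ that moves $X_i$ to $X$. Strong subadditivity gives
\[
\Delta_{X_i}(P_i)\ge\max\{\Xi(\omega_i),0\}.
\]

Replacing $v$ by a large multiple, we can arrange that $P_i\cup X_i\subset P_{i+1}\setminus X_{i+1}$ for all $i$. Since $\Delta$ is additive and non-negative,
\[
\sum_{i=1}^k\Delta_{X_i}(P_i)\le\Delta(P_1\setminus X_1,P_k\cup X_k)\le\sup_{X'}\Delta_{X'}(\Lambda).
\]
The right-hand side is finite by Theorem~\ref{thm:main}. So $\max\{\Xi(\omega_i),0\}\to0$ almost surely. These random variables are identically distributed, so they vanish almost surely.

\step2 Almost surely, $\Xi\le0$ holds simultaneously for all $X$ and all $(\Lambda,\varepsilon)$ with rational apex and rational angles. Given any $(\Lambda,\varepsilon)$, there is a rational pair $(\Lambda',\varepsilon')$ such that $\Lambda_{-\varepsilon}\subset\Lambda'_{-\varepsilon'}$ and $\Lambda'_{\varepsilon'}\subset\Lambda_\varepsilon$ on $\ZZ^2$. To see this, keep the apex if it is a lattice site. Otherwise the apex has positive distance from the lattice, so moving it slightly changes the directions of all sites by a uniformly small angle. By strong subadditivity, $\Xi\le0$ then holds for all $\Lambda$, $\varepsilon$ and $X$.

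\step3 Fix such an $\omega$, an apex and an axis. Let $\Lambda(\varphi)$ be the cone with half-angle $\varphi$. The functions
\[
g_X(\varphi)=S\big(X|\Lambda(\varphi)\setminus X\big),\qquad\tilde g_X(\varphi)=S\big(X|\Lambda(\varphi)^c\setminus X\big)
\]
are monotone and satisfy $g_X(\varphi+\varepsilon)+\tilde g_X(\varphi-\varepsilon)\le0$. There are countably many $X$, so all these functions are continuous outside one countable set. For $\varphi$ outside this set, $\Delta_X(\Lambda(\varphi))=0$ for all $X$. Theorem~\ref{thm:suff} gives Haag duality for $\Lambda(\varphi)$.

Finally, given $\Lambda$ and $\varepsilon$, choose a cone $\hat\Lambda$ between $\Lambda$ and $\Lambda_\varepsilon$ that satisfies Haag duality. Then $\cR(\Lambda^c)'\subset\cR(\hat\Lambda^c)'=\cR(\hat\Lambda)\subset\cR(\Lambda_\varepsilon)$.
\end{proof}

The two conclusions of this theorem are in fact equivalent for any pure state \cite{Almost}. By \cite{Og}, almost every member of the family has a braided $C^*$-tensor category of superselection sectors. The theorem also has a consequence for a single state with no symmetry.

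\begin{corollary}
The weak$^*$ closure of the set of translates of any gapped ground state contains a gapped ground state that satisfies approximate Haag duality.
\end{corollary}

\begin{proof}
The pairs of an interaction and a gapped ground state with given $(d,R_0,J,\gamma)$ form a compact set for pointwise convergence. So the closure consists of gapped ground states. It carries a translation-invariant probability measure by the Markov--Kakutani theorem, and Theorem~\ref{thm:stat} applies.
\end{proof}

\appendix

\section{Estimates on modular vectors}\label{app}

\subsection{Statement and proof}

Let $\psi$ be a unit vector in a finite-dimensional tensor product, with marginals $\rho_A$. Powers and logarithms are taken on supports. Put $\zeta_A=-(\log\rho_A)\psi$. Part (c) below uses the resolvent method of Petz, in the quantitative form of Carlen and Vershynina \cite{CV}.

\begin{lemma}\label{lem:app}
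Let $A$ and $\sx$ be disjoint subsystems, where $\sx$ has dimension $n\ge2$. The following hold with universal constants.
\begin{enumerate}
\item[(a)] The function $F(z)=\rho_A^z\rho_{A\sx}^{-z}\psi$ satisfies $F(0)=\psi$ and $F'(0)=\zeta_{A\sx}-\zeta_A$. For real $t$ and $k=1,2$, we have $\|F^{(k)}(it)\|\le C\log^kn$.
\item[(b)] If $b$ is a contraction supported in $A$ or outside $A\sx$, then
\[
\|b(\zeta_{A\sx}-\zeta_A)\|\le C\|b\psi\|^{1/2}\log n .
\]
\item[(c)] If $\hat A\supset A$ is disjoint from $\sx$ and $S(\sx|A)-S(\sx|\hat A)\le\eta\le1/2$, then
\[
\|(\zeta_{A\sx}-\zeta_A)-(\zeta_{\hat A\sx}-\zeta_{\hat A})\|^2\le C\eta\log(n/\eta).
\]
\item[(d)] For a density matrix $\sigma$ on $\sx$ and $0<\epsilon<1/2$,
\[
\|\zeta_\sx+\log(\sigma+\epsilon)\psi\|\le\sqrt{n\epsilon}+C\log(1/\epsilon)\,\|\rho_\sx-\sigma\|_1^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Identify $\psi$ with the Hilbert--Schmidt operator $\rho_{A\sx}^{1/2}$. Then $F(z)=\mathsf D^z\psi$, where $\mathsf D(a)=\rho_Aa\rho_{A\sx}^{-1}$. We have $\|\mathsf D^{1/2}\psi\|^2\le n$. Since $\rho_{A\sx}\le n\,\rho_A\otimes1$, we also have $\|\mathsf D^{-1/2}\psi\|^2=\Tr(\rho_A^{-1}\rho_{A\sx}^2)\le n$. So in the state $\psi$, the probability that $|\log\mathsf D|>t$ is at most $2ne^{-t}$. This gives the bounds on the derivatives.

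(b) Passing to complements if necessary, assume that $b$ is supported outside $A\sx$. Then $\|bF(it)\|\le\|b\psi\|$ for all real $t$. By (a) and Taylor's formula, $\|bF'(0)\|\le2\|b\psi\|/t+Ct\log^2n$ for all $t>0$. Optimize over $t$.

(c) The vectors $\zeta$ and the entropies depend continuously on $\psi$, so we may assume that $\rho_{\hat A\sx}$ is invertible. Define $\hat{\mathsf D}$ as in (a) with $\hat A$ in place of $A$, and put $\xi=\rho_{\hat A\sx}^{1/2}$. The isometry $\mathsf V(a\rho_{A\sx}^{1/2})=a\xi$ satisfies $\mathsf V^*\hat{\mathsf D}\mathsf V=\mathsf D$. Hence
\[
R_t=(t+\hat{\mathsf D})^{-1}-\mathsf V(t+\mathsf D)^{-1}\mathsf V^*
\]
satisfies $0\le R_t\le1/t$. The vector to be estimated is $\int_0^\infty R_t\xi\,dt$, and
\[
\int_0^\infty\langle\xi,R_t\xi\rangle\,dt=S(\sx|A)-S(\sx|\hat A)\le\eta .
\]
Put $a=\eta/n$. Since $\|R_t\xi\|^2\le\langle\xi,R_t\xi\rangle/t$, the Cauchy--Schwarz inequality bounds the integral over $[a,1/a]$ by $(2\eta\log(1/a))^{1/2}$. The moment bounds in the proof of (a) give $\|R_t\xi\|\le\sqrt n\min(t^{-1/2},t^{-3/2})$. So the rest of the integral has norm at most $4\sqrt\eta$.

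(d) Since $\log^2(1+u)\le u$ for $u\ge0$, replacing $\log\rho_\sx$ by $\log(\rho_\sx+\epsilon)$ changes $\zeta_\sx$ by at most $\sqrt{n\epsilon}$. For $p,q\in[0,1]$ we have
\[
\sqrt p\,|\log(p+\epsilon)-\log(q+\epsilon)|\le C\log(1/\epsilon)\,|\sqrt p-\sqrt q|,
\]
as one sees by treating $q\le p/4$ and $q>p/4$ separately. Expand in the eigenbases of $\rho_\sx$ and $\sigma$. This bounds the remaining difference by $C\log(1/\epsilon)\|\sqrt{\rho_\sx}-\sqrt\sigma\|_2$. The Powers--St{\o}rmer inequality completes the proof.
\end{proof}

\end{document}
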